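\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ip}{\mathbin{\lrcorner}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\title[A sharp fractional Sobolev inequality on submanifolds]{A sharp fractional Sobolev inequality on submanifolds of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a fractional Michael--Simon inequality on every smooth oriented submanifold of Euclidean space, with no convexity assumption and in any codimension. The curvature term is the fractional second fundamental form. In the Hilbertian case both constants are optimal, the Sobolev constant is Lieb's Euclidean one, and equality forces the submanifold to be a round sphere. As an application, round spheres uniquely minimize the $H^s$ seminorm of the Gauss map among compact $n$-dimensional submanifolds of given volume, whenever $2s<n$.
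\end{abstract}

\maketitle

\section{Introduction}

Fix integers $N>n\geq1$. By a \emph{submanifold} $\Sigma\subset\R^N$ we always mean one that is nonempty, smooth, $n$-dimensional, oriented, properly embedded, and without boundary. It may be disconnected or unbounded. We write $\sigma$ for its volume measure and $\tau:\Sigma\to\Lambda^n\R^N$ for its unit tangent $n$-vector (the Gauss map). For $s\in(0,1)$ and $p\geq1$, set
\[
[u]_{W^{s,p}(\Sigma)}^p:=\int_\Sigma\!\int_\Sigma\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,d\sigma(x)\,d\sigma(y),
\qquad
c_{s,p}^p(x):=\int_\Sigma\frac{|\tau(x)-\tau(y)|^p}{|x-y|^{n+sp}}\,d\sigma(y).
\]
We abbreviate $H^s:=W^{s,2}$ and $c_s:=c_{s,2}$. On a hypersurface with unit normal $\nu$ one has $|\tau(x)-\tau(y)|=|\nu(x)-\nu(y)|$. Thus $c_s^2$ is the squared \emph{fractional second fundamental form}, which for $s>1/2$ is the potential in the Jacobi operator of the fractional perimeter of order $2s-1$; see \cite{DPW,FFMMM}.

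Suppose that $2s<n$ and put $q:=2n/(n-2s)$. When $\Sigma=\R^n$, a theorem of Lieb \cite{Lieb} gives
\begin{equation}\label{lieb}
[u]_{H^s(\R^n)}^2\geq S_{n,s}\|u\|_{L^q(\R^n)}^2,
\qquad
S_{n,s}:=\frac{2^{1-2s}\pi^{n/2}\,\Gamma(1-s)}{s\,\Gamma(\frac n2-s)}\,|\Sp^n|^{2s/n},
\end{equation}
for all $u\in H^s(\R^n)$, and $S_{n,s}$ is the best constant. On a curved $\Sigma$ an additional term is needed, as one sees by taking $\Sigma$ compact and $u=1$. In the classical inequality of Michael--Simon and Allard this term involves the mean curvature. Its direct fractional analogue, with the nonlocal mean curvature, holds on convex hypersurfaces \cite{CCC} but is false in general \cite{JP}.

We show that with $c_s$ as the curvature term, \eqref{lieb} extends to all submanifolds with no loss in the constant.

\begin{theorem}\label{main}
Let $s\in(0,1)$ with $2s<n$, and let $\Sigma\subset\R^N$ be a submanifold. Every compactly supported Lipschitz function $u:\Sigma\to\R$ satisfies
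\begin{equation}\label{main ineq}
[u]_{H^s(\Sigma)}^2+\frac{n-2s}{4s}\int_\Sigma c_s^2\,u^2\,d\sigma\geq S_{n,s}\|u\|_{L^q(\Sigma)}^2.
\end{equation}
For $u\not\equiv0$, equality holds if and only if $\Sigma$ is a round $n$-sphere and $u=\pm\ell^{\,s-n/2}$, where $\ell$ is an affine function which is positive on $\Sigma$.
\end{theorem}

From now on we write
\[
\kappa:=\frac{n-2s}{4s}=\frac1{q-2}.
\]

\begin{remark}
The constant $S_{n,s}$ in \eqref{main ineq} cannot be increased, and $\kappa$ cannot be decreased. For compact $\Sigma$, the choice $u=1$ gives the sharp bound
\[
[\tau]_{H^s(\Sigma)}^2\geq\kappa^{-1}S_{n,s}\,\sigma(\Sigma)^{1-2s/n}.
\]
Mas \cite{Mas} proved the endpoint $s=0$ of this bound for hypersurfaces. For $s>0$ he obtained a nonsharp version involving the diameter and asked for the sharp one, singling out the case of the fractional second fundamental form.
\end{remark}

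For the other exponents we obtain the inequality with a universal constant, which we do not claim to be optimal.

\begin{theorem}\label{all p}
Let $s\in(0,1)$ and $p\geq1$ with $sp<n$, and put $p^*:=np/(n-sp)$. There is $C>0$, depending only on $n$, $s$, and $p$, such that
\[
\|u\|_{L^{p^*}(\Sigma)}^p\leq C\Big([u]_{W^{s,p}(\Sigma)}^p+\int_\Sigma c_{s,p}^p\,|u|^p\,d\sigma\Big)
\]
for every submanifold $\Sigma\subset\R^N$ and every compactly supported Lipschitz function $u$ on $\Sigma$.
\end{theorem}

The paper is arranged as follows. Section \ref{s:angle} relates the variation of the Gauss map to a M\"obius invariant, the conformal angle. In Section \ref{s:curv} we check the optimality of the constants, show that the curvature term controls the density of $\Sigma$, and deduce Theorem \ref{all p}. Section \ref{s:appl} contains applications and open problems. Theorem \ref{main} is proved in Section \ref{s:proof}, which opens with an outline of the argument.

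Sobolev inequalities with a constant independent of the submanifold go back to Allard \cite{Allard} and Michael and Simon \cite{MS}. Brendle \cite{Brendle} found the best constant for $p=1$ in codimension at most two, and Case and Mengesha \cite{CM} proved the sharp inequality for $p=2$. In the fractional setting, inequalities with nonsharp constants are due to Cabr\'e and Cozzi \cite{CC} and Thompson \cite{Thompson} on nonlocal minimal surfaces, and to Cabr\'e, Cozzi, and Csat\'o \cite{CCC} and Csat\'o and Roy \cite{CR} on convex hypersurfaces. The question of removing convexity was raised in \cite{CCC}. Julin and Palatucci \cite{JP} showed that, with the nonlocal mean curvature of order $s$, this is impossible when $sp<n/(n+1)$. Our theorems remove convexity by changing the curvature term. For sharp lower bounds on another family of nonlocal curvature integrals, the tangent-point energies, see \cite{DD,DvdM}.

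\section{The conformal angle}\label{s:angle}

This section collects the two-point quantities on which everything else is built. For $v\in\R^N$, let $v\ip{}$ be the adjoint of $v\wedge{}$. If $\eta\in\Lambda^n\R^N$ and $(e_j)$ is an orthonormal basis of $\R^N$, then
\begin{equation}\label{algebra}
v\ip(w\wedge\eta)=(v\cdot w)\eta-w\wedge(v\ip\eta),
\qquad
\sum_j e_j\wedge(e_j\ip\eta)=n\eta.
\end{equation}
We often indicate evaluation by a subscript, as in $u_x:=u(x)$ and $\tau_x:=\tau(x)$. Note that $v\ip\tau_x$ depends only on the component of $v$ tangent to $\Sigma$ at $x$.

For distinct $x,y\in\Sigma$, put $r:=|x-y|$, $e:=(y-x)/r$, and
\[
A:=\langle e\ip\tau_x,e\ip\tau_y\rangle,\qquad
B:=\langle e\wedge\tau_x,e\wedge\tau_y\rangle,\qquad
D:=|\tau_x-\tau_y|^2.
\]
These functions are bounded and symmetric in $(x,y)$. By \eqref{algebra}, $A+B=\langle\tau_x,\tau_y\rangle$. Also $-4B\leq|e\wedge(\tau_x-\tau_y)|^2$. Hence
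\begin{equation}\label{ABD}
D=2(1-A-B),\qquad -B\leq D/4.
\end{equation}

Let $R_v$ be the reflection across $v^\perp$. It acts on $n$-vectors by $R_e\eta=\eta-2e\wedge(e\ip\eta)$. The \emph{conformal angle} $\psi=\psi(x,y)\in[0,\pi]$, familiar from the theory of M\"obius energies \cite{KS}, is defined by
\[
\cos\psi:=-\langle R_e\tau_x,\tau_y\rangle=A-B.
\]
On a hypersurface, $\cos\psi=\nu_x\cdot R_e\nu_y$, which is the quantity behind the reflection argument of \cite{Mas}. Since $\Sigma$ is smooth, $|e\wedge\tau_x|\leq Cr$ on compact subsets. On such subsets we therefore have
\begin{equation}\label{diag}
|B|+D\leq Cr^2,\qquad 0\leq1-\cos\psi=\tfrac12D+2B\leq Cr^2.
\end{equation}

Let $\Psi$ be a M\"obius transformation of $\R^N\cup\{\infty\}$ which is finite on $\Sigma$, and let $\rho>0$ be its conformal factor. Orient $\widetilde\Sigma:=\Psi(\Sigma)$ by means of $\Psi$. Then
\begin{equation}\label{mobius}
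|\Psi(x)-\Psi(y)|^2=\rho_x\rho_y\,r^2,\qquad
\Psi^*d\widetilde\sigma=\rho^n\,d\sigma,\qquad
\widetilde\psi(\Psi(x),\Psi(y))=\psi(x,y).
\end{equation}
These facts are classical. For the last one, it is enough to consider $\Psi(x)=x/|x|^2$. In this case $\widetilde\tau_{\Psi(x)}=R_x\tau_x$, and the claim follows from $R_{\Psi(x)-\Psi(y)}=R_yR_{x-y}R_x$, an identity between reflections of a plane containing $0$, $x$, and $y$.

When $\Sigma$ lies in a sphere, the conformal angle bounds the variation of the Gauss map from below.

\begin{lemma}\label{l:sphere}
If $\Sigma$ is contained in the unit sphere of $\R^N$, then
\[
D=r^2\cos\psi+|x\wedge\tau_x-y\wedge\tau_y|^2.
\]
\end{lemma}

\begin{proof}
We have $x\ip\tau_x=y\ip\tau_y=0$. Thus $x\wedge\tau_x$ and $y\wedge\tau_y$ have unit length, $y\ip\tau_x=r\,e\ip\tau_x$, and $x\ip\tau_y=-r\,e\ip\tau_y$. By \eqref{algebra},
\[
\begin{split}
\langle x\wedge\tau_x,y\wedge\tau_y\rangle
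&=(x\cdot y)\langle\tau_x,\tau_y\rangle-\langle y\ip\tau_x,x\ip\tau_y\rangle\\
&=(1-\tfrac12r^2)(A+B)+r^2A=1-\tfrac12D+\tfrac12r^2\cos\psi.\qedhere
\end{split}
\]
\end{proof}

On $\Sp^n\subset\R^{n+1}$ we have $D=r^2$, and $x\wedge\tau_x$ is constant. Hence $\cos\psi=1$ on every round sphere.

We close the section with two consequences of Stokes' theorem. Let $v$ be a compactly supported Lipschitz function on $\Sigma$, with tangential gradient $\nabla v$, and let $\phi$ be $C^1$ near $\supp v$. Since $\int_\Sigma d(\phi v)\wedge\omega=0$ for every constant $(n-1)$-form $\omega$,
\begin{equation}\label{stokes}
\int_\Sigma\phi\,\nabla v\ip\tau\,d\sigma=-\int_\Sigma v\,\nabla\phi\ip\tau\,d\sigma.
\end{equation}
Fix $x\in\Sigma$ and $z\in\R$, and let $W(y):=r^{-n-2z}(y-x)\ip\tau_x$. By \eqref{algebra},
\[
\sum_j\langle\partial_jW,e_j\ip\tau_y\rangle=\frac{n(A+B)-(n+2z)A}{r^{n+2z}}=-\frac{2zA-nB}{r^{n+2z}}.
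\]
Applying \eqref{stokes} to the components of $W$, we obtain
\begin{equation}\label{null}
\int_\Sigma v_y\,\frac{2zA-nB}{r^{n+2z}}\,d\sigma(y)
=\int_\Sigma\frac{\langle(y-x)\ip\tau_x,\nabla v_y\ip\tau_y\rangle}{r^{n+2z}}\,d\sigma(y)
\quad\text{if $x\notin\supp v$ or $z\leq-n$.}
\end{equation}

\section{On the curvature term}\label{s:curv}

We first test \eqref{main ineq} on examples. On $\Sp^n$, integration in the polar angle gives
\[
c_s^2=\int_{\Sp^n}|x-y|^{2-n-2s}\,d\sigma(y)=\frac{2^{2-2s}\pi^{n/2}\,\Gamma(1-s)}{\Gamma(\frac n2+1-s)}.
\]
Comparing with \eqref{lieb}, we find
\begin{equation}\label{sphere value}
\kappa\int_{\Sp^n}c_s^2\,d\sigma=S_{n,s}\,|\Sp^n|^{2/q}.
\end{equation}
By scaling, constants give equality in \eqref{main ineq} on every round sphere, so $\kappa$ cannot be decreased. The case of an $n$-plane shows that $S_{n,s}$ cannot be increased, whatever the coefficient of the curvature term.

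Next we explain why $c_{s,p}$ is a suitable curvature. The seminorm $[u]_{W^{s,p}(\Sigma)}$ is weak near points where $\Sigma$ has low density, and the following lemma says that $c_{s,p}$ is large at such points.

\begin{lemma}\label{l:density}
There is $\delta>0$, depending only on $n$, $s$, and $p$, such that
\[
R^{-n}\sigma(B_R(x))+R^{sp}c_{s,p}^p(x)\geq2\delta\quad\text{for all $x\in\Sigma$ and $R>0$.}
\]
\end{lemma}

\begin{proof}
By scaling we may take $R=1$. Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$, and let $h(t):=(1+t^s)\zeta(t)$. We use \eqref{null} with $z=0$ and $v_y=h(r)(1-\zeta(r/\epsilon))$. As $y\to x$ we have $A\to1$ and $B=O(r^2)$. Letting $\epsilon\downarrow0$ therefore gives
\begin{equation}\label{residue}
|\Sp^{n-1}|=\int_\Sigma\frac{-rh'(r)A-nh(r)B}{r^n}\,d\sigma(y).
\end{equation}
The functions $h$ and $rh'$ are bounded, and $nh-rh'\geq0$. By \eqref{ABD}, for $r<1$ the numerator in \eqref{residue} equals
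\[
-rh'+\tfrac12rh'D-(nh-rh')B\leq-sr^s+C\chi_{\{r\geq1/2\}}+CD.
\]
If $CD>sr^s$, then $|\tau_x-\tau_y|\geq(s/C)^{1/2}r^s$. Since $D\leq4$, it follows in every case that $CD-sr^s\leq C'r^{-sp}|\tau_x-\tau_y|^p$. Here $C$ and $C'$ depend only on $n$, $s$, and $p$. Thus \eqref{residue} yields $|\Sp^{n-1}|\leq2^nC\sigma(B_1(x))+C'c_{s,p}^p(x)$.
\end{proof}

Theorem \ref{all p} now follows from an averaging argument of Brezis, which is used in a similar way in \cite[Proposition 5.2]{CC}.

\begin{proof}[Proof of Theorem \ref{all p}]
Normalize $\|u\|_{L^{p^*}(\Sigma)}=1$ and set
\[
F(x):=\int_\Sigma\frac{|u_x-u_y|^p}{r^{n+sp}}\,d\sigma(y)+c_{s,p}^p(x)|u_x|^p.
\]
We claim that
\[
|u_x|\leq CR^sF(x)^{1/p}+CR^{-n/p^*}\quad\text{for all $R>0$.}
\]
This is clear if $R^{sp}c_{s,p}^p(x)\geq\delta$. Otherwise $\sigma(B_R(x))\geq\delta R^n$ by Lemma \ref{l:density}. In that case we average $|u_x|\leq|u_x-u_y|+|u_y|$ over $y\in\Sigma\cap B_R(x)$ and apply H\"older's inequality to each term.

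If $u_x\neq0$, choose $R$ so that $CR^{-n/p^*}=|u_x|/2$. Since $1+sp^*/n=p^*/p$, this gives $|u_x|^{p^*}\leq C'F(x)$. Integration over $\Sigma$ finishes the proof.
\end{proof}

\begin{remark}
If $\Sigma$ is compact, \eqref{residue} also holds with $h=1$. For hypersurfaces, see Bushling \cite{Bushling} for this identity. Together with \eqref{ABD}, it gives $\int_\Sigma Dr^{-n}\,d\sigma(y)\geq4|\Sp^{n-1}|/n$ at every $x\in\Sigma$. Integrating in $x$, we recover for smooth boundaries the sharp inequality of \cite{Mas} for $s=0$ and $p=2$.
\end{remark}

\section{Applications to nonlocal curvature integrals}\label{s:appl}

We give two applications of Theorem \ref{main}. The first concerns the Gauss map itself. Observe that $\int_\Sigma c_s^2\,d\sigma=[\tau]_{H^s(\Sigma)}^2$.

\begin{corollary}\label{c:gauss}
Let $s\in(0,1)$ with $2s<n$, and let $\Sigma\subset\R^N$ be a compact submanifold.
\begin{itemize}
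\item[$(i)$] For every $m\geq2$,
\[
\int_\Sigma c_s^m\,d\sigma\geq(S_{n,s}/\kappa)^{m/2}\,\sigma(\Sigma)^{1-ms/n},
\]
with equality if and only if $\Sigma$ is a round sphere.
\item[$(ii)$] For $0<\beta\leq\kappa$, the lowest eigenvalue of the form $[u]_{H^s(\Sigma)}^2+\beta\int_\Sigma c_s^2u^2\,d\sigma$ on $L^2(\Sigma)$ is at least $\beta\kappa^{-1}S_{n,s}\,\sigma(\Sigma)^{-2s/n}$. Round spheres attain this value.
\end{itemize}
\end{corollary}

\begin{proof}
For $m=2$, $(i)$ is Theorem \ref{main} with $u=1$. Larger values of $m$ follow by H\"older's inequality, which is an equality on round spheres because $c_s$ is constant there. For $(ii)$, the form is at least $\beta/\kappa$ times the left-hand side of \eqref{main ineq}, and $\|u\|_{L^q}^2\geq\sigma(\Sigma)^{-2s/n}\|u\|_{L^2}^2$. Constants on a round sphere give equality at each step.
\end{proof}

For $m=n/s$ the bound in $(i)$ is scale invariant. It is a nonlocal counterpart, in any codimension, of the inequalities of Fenchel, Willmore, and Chen.

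The second application concerns nonlocal minimal surfaces. Let $n\geq2$ and $\alpha\in(0,1)$, and let $\Sigma\subset\R^{n+1}$ be a smooth boundary whose nonlocal mean curvature of order $\alpha$ vanishes. Put $s:=(1+\alpha)/2$. By the second variation formula of \cite{DPW,FFMMM}, an open set $U\subset\Sigma$ is stable when
\[
\int_\Sigma c_s^2u^2\,d\sigma\leq[u]_{H^s(\Sigma)}^2\quad\text{for all $u\in C_c^\infty(U)$.}
\]

\begin{corollary}
In this setting, let $\Lambda:=\frac{4s}{n+2s}S_{n,s}$. If $U$ is stable, then $[u]_{H^s(\Sigma)}^2\geq\Lambda\|u\|_{L^q(\Sigma)}^2$ for all $u\in C_c^\infty(U)$. If $\|c_s\|_{L^{n/s}(U)}^2\leq\Lambda$, then $U$ is stable.
\end{corollary}

\begin{proof}
Note that $\Lambda=S_{n,s}/(1+\kappa)$. The first claim follows by inserting the stability inequality into \eqref{main ineq}. Under the second hypothesis, H\"older's inequality and \eqref{main ineq} give
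\[
(1+\kappa)\int_\Sigma c_s^2u^2\,d\sigma\leq S_{n,s}\|u\|_{L^q(\Sigma)}^2\leq[u]_{H^s(\Sigma)}^2+\kappa\int_\Sigma c_s^2u^2\,d\sigma.\qedhere
\]
\end{proof}

Several questions are left open. The proof of Theorem \ref{main} rests on a M\"obius covariance which we only have for $p=2$. It gives neither the best constants in Theorem \ref{all p} nor the sharp lower bound for $[\tau]_{W^{s,p}(\Sigma)}$ when $p\neq2$, and the case $p=1$ seems particularly interesting. We also use orientability and smoothness, and we do not know whether \eqref{main ineq} extends to all integral cycles.

\section{Proof of Theorem \ref{main}}\label{s:proof}

We begin with an outline. The left-hand side of \eqref{main ineq} is not M\"obius covariant, so we replace it by a smaller form which is. Writing $\iint$ for integration over $\Sigma\times\Sigma$ with respect to $\sigma\times\sigma$, define
\begin{equation}\label{def Q}
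L(u):=\iint\Big(A-\frac n{2s}B\Big)\frac{(u_x-u_y)^2}{r^{n+2s}},
\qquad
Q(u):=L(u)+\kappa\iint\frac{D\,u_xu_y}{r^{n+2s}}.
\end{equation}
Using $2u_xu_y=u_x^2+u_y^2-(u_x-u_y)^2$, \eqref{ABD}, and $\frac n{2s}=1+2\kappa$, we can also write
\begin{equation}\label{Q Phi}
Q(u)=\iint\Phi\,\frac{(u_x-u_y)^2}{r^{n+2s}}+\kappa\int_\Sigma c_s^2u^2\,d\sigma,
\end{equation}
where
\[
\Phi:=A-\frac n{2s}B-\frac\kappa2D=\cos\psi-\kappa(1-\cos\psi).
\]
Consequently,
\begin{equation}\label{defect}
[u]_{H^s(\Sigma)}^2+\kappa\int_\Sigma c_s^2u^2\,d\sigma
=Q(u)+(1+\kappa)\iint(1-\cos\psi)\frac{(u_x-u_y)^2}{r^{n+2s}}.
\end{equation}
Theorem \ref{main} will follow from the next, stronger, statement.

\begin{proposition}\label{prop}
Let $\Sigma$ be compact. Then $Q(u)\geq S_{n,s}\|u\|_{L^q(\Sigma)}^2$ for every nonnegative $u\in H^s(\Sigma)$. If equality holds and $u\not\equiv0$, then $u$ vanishes outside one component $\Sigma_0$ of $\Sigma$, this component is a round sphere, and $u=\ell^{\,s-n/2}$ on $\Sigma_0$ for an affine function $\ell$ which is positive there.
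\end{proposition}

The proof has three ingredients. First, $L\geq0$ even though its kernel can change sign. Second, $Q$ is M\"obius covariant. Third, when $\Sigma$ lies in a sphere, the second variations of $Q$ along the coordinate functions add up to an expression with a sign. This forces a minimizer of $Q(u)/\|u\|_{L^q}^2$, once centered, to be a constant on a great sphere.

The idea of centering a minimizer and testing with coordinate functions is due to Frank and Lieb \cite{FL}. Case and Mengesha \cite{CM} applied it to the local inequality on submanifolds, together with an existence argument in the style of Aubin \cite{Aubin}, and we follow that scheme. What is new here is the form $Q$ and its three properties. To prove the first two we use analytic continuation in the exponent, as is done for Riesz energies in \cite{OS}.

\subsection{A M\"obius covariant form}

In this subsection $\Sigma$ is compact. By \eqref{diag}, $L$ and $Q$ are continuous quadratic forms on $H^s(\Sigma)$.

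\begin{lemma}\label{l:positive}
We have $L(u)\geq0$ for all $u\in H^s(\Sigma)$. If $L(u)=0$, then $u$ is constant on each component of $\Sigma$.
\end{lemma}

\begin{proof}
Suppose first that $u$ is smooth, and put $J:=\nabla u\ip\tau$. For $z\in\mathbb C$ let
\[
G_z(r):=\frac{r^{2-n-2z}-1}{n+2z-2}.
\]
This is an entire function of $z$, equal to $-\ln r$ when $n+2z=2$, and $\nabla_xG_z=r^{-n-2z}(y-x)$. We claim that, for real $z\leq-n$,
\begin{equation}\label{twice}
\iint\Big(zA-\frac n2B\Big)\frac{(u_x-u_y)^2}{r^{n+2z}}
=-\iint\frac{(2zA-nB)\,u_xu_y}{r^{n+2z}}
=\iint G_z(r)\langle J_x,J_y\rangle.
\end{equation}
For the first equality, expand the square and note that the terms with $u_x^2$ and $u_y^2$ vanish by \eqref{null} with $v=1$. For the second, use \eqref{null} with $v=u$, and then \eqref{stokes} in the variable $x$.

The first and last integrals in \eqref{twice} converge absolutely and locally uniformly in $\{\re z<1\}$, so they are holomorphic there. They therefore agree at $z=s$:
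\[
sL(u)=\iint G_s(r)\langle J_x,J_y\rangle.
\]

Put $\gamma:=n+2s-2\in(-2,n)$. Then
\[
G_s(r)=\frac1{2\Gamma(1+\gamma/2)}\int_0^\infty(e^{-tr^2}-e^{-t})\,t^{\gamma/2-1}\,dt.
\]
For each $r$ the integrand has one sign, and $\iint|G_s|<\infty$, so Fubini's theorem applies. The term $e^{-t}$ contributes nothing, because $\int_\Sigma J\,d\sigma=0$ by \eqref{stokes}. Again by \eqref{stokes}, the Fourier transform of $J\sigma$ is $i\xi\ip T_u(\xi)$, where $T_u(\xi):=\int_\Sigma e^{-i\xi\cdot x}u\,\tau\,d\sigma$. Hence
\[
\iint e^{-tr^2}\langle J_x,J_y\rangle=(4\pi t)^{-N/2}\int_{\R^N}e^{-|\xi|^2/(4t)}\,|\xi\ip T_u(\xi)|^2\,d\xi.
\]
Integrating in $t$, and using $\gamma<N$, we obtain
\begin{equation}\label{fourier}
L(u)=C\int_{\R^N}|\xi|^{\gamma-N}\,|\xi\ip T_u(\xi)|^2\,d\xi,\qquad C=C(n,N,s)>0.
\end{equation}

For general $u\in H^s(\Sigma)$, density and Fatou's lemma give \eqref{fourier} with ``$\geq$'' in place of ``$=$''. Thus $L(u)\geq0$. If $L(u)=0$, then $\xi\ip T_u(\xi)=0$ for all $\xi$, so $\int_\Sigma u\,\nabla\phi\ip\tau\,d\sigma=0$ for every $\phi\in C_c^\infty(\R^N)$. Equivalently, $\int_\Sigma u\,d\omega=0$ for every smooth $(n-1)$-form $\omega$. This says that the distributional gradient of $u$ vanishes.
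\end{proof}

\begin{lemma}\label{l:covariant}
Let $\Psi$ be a M\"obius transformation which is finite on $\Sigma$, with conformal factor $\rho$. For $u\in H^s(\Sigma)$, define $\widetilde u$ on $\widetilde\Sigma=\Psi(\Sigma)$ by $\widetilde u\circ\Psi=\rho^{s-n/2}u$. Then $Q_{\widetilde\Sigma}(\widetilde u)=Q_\Sigma(u)$, and $|\widetilde u|^q\widetilde\sigma$ is the push-forward of $|u|^q\sigma$ under $\Psi$.
\end{lemma}

\begin{proof}
The second assertion follows from \eqref{mobius}, since $q(s-n/2)=-n$. For the first, we may assume by density that $u$ is smooth. For $\re z<1$ set
\[
P_z(\Sigma,u):=\iint\frac{(zA-\frac n2B)(u_x-u_y)^2+\frac{n-2z}4D\,u_xu_y}{r^{n+2z}},
\]
so that $P_s(\Sigma,u)=sQ_\Sigma(u)$. For real $z\leq-n$, the first equality in \eqref{twice} and \eqref{ABD} give
\[
P_z(\Sigma,u)=\iint\Big(\frac{n-2z}2-\frac{n+2z}2\cos\psi\Big)\frac{u_xu_y}{r^{n+2z}}.
\]
Define $\widetilde u^{(z)}$ by $\widetilde u^{(z)}\circ\Psi=\rho^{z-n/2}u$. The last formula and \eqref{mobius} show that
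\[
P_z(\widetilde\Sigma,\widetilde u^{(z)})=P_z(\Sigma,u)\quad\text{for real $z\leq-n$.}
\]
On both sides, the numerator in the definition of $P_z$ is entire in $z$ and is $O(r^2)$, locally uniformly in $z$. Both sides are thus holomorphic in $\{\re z<1\}$, and they agree at $z=s$.
\end{proof}

The next identity is the key to the sharp constant.

\begin{lemma}\label{l:key}
Suppose that $\Sigma$ lies in the unit sphere of $\R^N$. For every $u\in H^s(\Sigma)$,
\begin{equation}\label{key}
\begin{split}
&(1+\kappa)Q(u)-\kappa\sum_{i=1}^NQ(x_iu)\\
&\qquad=L(u)+\kappa\iint\Big(|x\wedge\tau_x-y\wedge\tau_y|^2+\kappa r^2(1-\cos\psi)\Big)\frac{u_xu_y}{r^{n+2s}}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Since $|x|=|y|=1$, we have $\sum_i(x_iu_x-y_iu_y)^2=(u_x-u_y)^2+r^2u_xu_y$. By \eqref{Q Phi},
\[
\sum_iQ(x_iu)=Q(u)+\iint r^2\Phi\,\frac{u_xu_y}{r^{n+2s}}.
\]
In view of \eqref{def Q}, the left-hand side of \eqref{key} therefore equals
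\[
L(u)+\kappa\iint(D-r^2\Phi)\frac{u_xu_y}{r^{n+2s}}.
\]
Finally, $D-r^2\Phi=D-r^2\cos\psi+\kappa r^2(1-\cos\psi)$, and Lemma \ref{l:sphere} applies.
\end{proof}

\subsection{Proof of Proposition \ref{prop} and Theorem \ref{main}}

For compact $\Sigma$, let
\[
Y:=\inf\{Q(u):\,u\in H^s(\Sigma),\ u\geq0,\ \|u\|_{L^q(\Sigma)}=1\}.
\]
By \eqref{def Q} and Lemma \ref{l:positive}, $Y\geq0$.

\begin{lemma}\label{l:exist}
If $Y<S_{n,s}$, then the infimum is attained.
\end{lemma}

\begin{proof}
We write $[\,\cdot\,]$ for the seminorm of $H^s(\Sigma)$. We first show that for every $\epsilon>0$ there is $C_\epsilon$ such that
\begin{equation}\label{almost}
S_{n,s}\|v\|_{L^q}^2\leq(1+\epsilon)[v]^2+C_\epsilon\|v\|_{L^2}^2\quad\text{for all $v\in H^s(\Sigma)$.}
\end{equation}
Cover $\Sigma$ by finitely many charts which distort Euclidean distances and measure by factors sufficiently close to $1$. Take smooth functions $\eta_i$, compactly supported in these charts, with $\sum_i\eta_i^2=1$. Applying \eqref{lieb} in each chart gives
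\[
S_{n,s}\|\eta_iv\|_{L^q}^2\leq(1+\epsilon)[\eta_iv]^2+C\|v\|_{L^2}^2.
\]
The last term accounts for the pairs of points of $\R^n$ one of which lies outside the image of the chart. Moreover, $\|v\|_{L^q}^2\leq\sum_i\|\eta_iv\|_{L^q}^2$ by the triangle inequality in $L^{q/2}$, and
\[
\sum_i[\eta_iv]^2=[v]^2+\iint\frac{v_xv_y\sum_i(\eta_i(x)-\eta_i(y))^2}{r^{n+2s}}\leq[v]^2+C\|v\|_{L^2}^2.
\]
This proves \eqref{almost}.

By \eqref{defect} and \eqref{diag}, $Q(v)-[v]^2$ is a bounded quadratic form on $L^2(\Sigma)$. A minimizing sequence $(u_j)$ is therefore bounded in $H^s(\Sigma)$. Along a subsequence, it converges to some $u\geq0$ weakly in $H^s$, strongly in $L^2$, and almost everywhere. Put $v_j:=u_j-u$ and $t:=\|u\|_{L^q}^q\in[0,1]$. Then $Y=Q(u)+[v_j]^2+o(1)$, and $\|v_j\|_{L^q}^q\to1-t$ by the Brezis--Lieb lemma \cite{BL}. Using \eqref{almost} and letting $\epsilon\downarrow0$, we get
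\[
Y\geq Yt^{2/q}+S_{n,s}(1-t)^{2/q}\geq Y+(S_{n,s}-Y)(1-t)^{2/q}.
\]
Hence $t=1$. Since $Q(u)\leq Y$, the function $u$ is a minimizer.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
We show that if $Y$ is attained at $u$, then $Y=S_{n,s}$ and $u$ has the form described in the proposition. By Lemma \ref{l:exist}, this excludes $Y<S_{n,s}$. It also settles the case of equality.

Enlarging the ambient space does not change $Q$. Regard $\Sigma$ as a subset of $\R^{N+1}$ and map it into $\Sp^N$ by an inversion. By Hersch's lemma \cite{Hersch,LY}, every Borel probability measure on $\Sp^N$ without atoms can be moved, by a M\"obius transformation preserving $\Sp^N$, to a measure with barycenter at the origin. Thanks to Lemma \ref{l:covariant}, we may thus assume that
\[
\Sigma\subset\Sp^N\qquad\text{and}\qquad\int_\Sigma x_i\,u^q\,d\sigma=0\quad\text{for $i=1,\dots,N+1$.}
\]

For $|t|<1$ the functions $(1\pm tx_i)u$ are nonnegative. Hence
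\[
Q((1\pm tx_i)u)\geq Y\|(1\pm tx_i)u\|_{L^q}^2=Y\Big(1+(q-1)t^2\int_\Sigma x_i^2u^q\,d\sigma\Big)+O(|t|^3).
\]
The average of the left-hand side over the two signs is $Y+t^2Q(x_iu)$. Letting $t\to0$ and summing over $i$, we obtain
\[
\sum_iQ(x_iu)\geq(q-1)Y=\frac{1+\kappa}\kappa\,Q(u).
\]
So the left-hand side of \eqref{key} is at most zero. Every term on its right-hand side is nonnegative, by Lemma \ref{l:positive} and because $u\geq0$. All these terms must vanish.

From $L(u)=0$ we see that $u$ is locally constant, so $\Sigma_0:=\{u>0\}$ is a nonempty union of components of $\Sigma$. From the vanishing of the double integral we see that the unit simple $(n+1)$-vector $x\wedge\tau_x$ is constant on $\Sigma_0$. The $(n+1)$-dimensional subspace $V$ which it represents contains every $x\in\Sigma_0$. Thus $\Sigma_0$ is an open and closed subset of the great $n$-sphere $V\cap\Sp^N$, and so equals it. It follows that $u$ is a multiple of $\chi_{\Sigma_0}$. By \eqref{def Q} and \eqref{sphere value},
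\[
Y=Q(u)=|\Sp^n|^{-2/q}\,\kappa\int_{\Sigma_0}\!\int_{\Sigma_0}\frac D{r^{n+2s}}\,d\sigma\,d\sigma=S_{n,s}.
\]

It remains to undo the M\"obius transformation. In the original position, $\Sigma_0$ is a round sphere on which $u$ is a positive multiple of $\rho^{n/2-s}$. The function $1/\rho$ is either constant or of the form $\lambda|x-w|^2$. In both cases its restriction to a round sphere is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u\not\equiv0$. Replacing $u$ by $|u|$ does not increase the left-hand side of \eqref{main ineq}, so we assume $u\geq0$. We may also assume $[u]_{H^s(\Sigma)}<\infty$. Since $u$ has compact support, this implies
\begin{equation}\label{growth}
\int_\Sigma(1+|y|)^{-n-2s}\,d\sigma(y)<\infty.
\end{equation}
All the integrals in \eqref{def Q}--\eqref{defect} then converge absolutely.

We reduce to the compact case by doubling. Take $\chi,h\in C_c^\infty(\Sigma)$ with values in $[0,1]$, such that $\chi=1$ near $\supp u$ and $h=1$ near $\supp\chi$. Let $\theta\in(0,1)$ be a regular value of $h$, and set
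\[
\widehat\Sigma:=\Big\{(x,t)\in\Sigma\times\R:\,(t+1)^2=\frac{h(x)-\theta}{1-\theta}\Big\}\subset\R^{N+1}.
\]
This is the smooth boundary of a compact domain in $\Sigma\times\R$. It coincides with $\Sigma\times\{0\}$ near $\supp\chi\times\{0\}$, and we orient it so that the two orientations agree there. Extending by zero, we regard $u$ and $\chi$ as functions on $\widehat\Sigma$.

We claim that $Q_\Sigma(u)=Q_{\widehat\Sigma}(u)$. The last integral in \eqref{def Q} involves only $\supp u$, so we need only compare the two values of $L$. Since $\chi u=u$,
\[
(u_x-u_y)^2=(u_x-u_y)^2\chi_x\chi_y+u_x^2(1-\chi_y)+u_y^2(1-\chi_x).
\]
The first term contributes equally on $\Sigma$ and on $\widehat\Sigma$. For the other two, it suffices to show that for $x\in\supp u$ the identity
\begin{equation}\label{tail}
\int(1-\chi_y)\frac{2sA-nB}{r^{n+2s}}\,d\sigma(y)
=-\int\frac{\langle(y-x)\ip\tau_x,\nabla\chi_y\ip\tau_y\rangle}{r^{n+2s}}\,d\sigma(y)
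\end{equation}
holds on both submanifolds, because its right-hand side is the same for both. On $\widehat\Sigma$ it is \eqref{null} with $v=1-\chi$. On $\Sigma$, apply \eqref{null} with $v_y=\zeta(|y|/R)-\chi_y$, where $\zeta$ is as in the proof of Lemma \ref{l:density} and $R$ is large. The term containing the derivative of $\zeta$ is bounded by
\[
C\int_{\Sigma\cap\{R/2\leq|y|\leq R\}}|y|^{-n-2s}\,d\sigma(y),
\]
which tends to zero as $R\to\infty$ by \eqref{growth}. This proves \eqref{tail} and the claim. Inequality \eqref{main ineq} now follows from \eqref{defect} on $\Sigma$ and Proposition \ref{prop} on $\widehat\Sigma$.

Suppose that equality holds. By Proposition \ref{prop}, $\Sigma_0:=\{u>0\}$ is a round $n$-sphere, hence a component of $\Sigma$, and $u=\ell^{\,s-n/2}$ on it. Since $\Sigma_0$ is connected, the original function had one sign before we took its absolute value. The last term in \eqref{defect} must also vanish. If there were a point $y\in\Sigma\setminus\Sigma_0$, this would give $\cos\psi(x,y)=1$, that is, $R_{x-y}\tau_x=-\tau_y$, for all $x\in\Sigma_0$. But $R_{x-y}\tau_x$ is the Gauss map of the image of $\Sigma_0$ under an inversion centered at $y$. That image is a round sphere, whose Gauss map is not constant. Therefore $\Sigma=\Sigma_0$.

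Conversely, let $\Sigma$ be a round sphere and $u=\pm\ell^{\,s-n/2}$. Since $\cos\psi=1$, the left-hand side of \eqref{main ineq} equals $Q(u)$. A positive affine function on $\Sigma$ is either constant or equal to $\lambda|x-w|^2$ for some $\lambda>0$ and $w\notin\Sigma$. In the second case, the inversion centered at $w$ turns $u$ into a constant on another round sphere, in the sense of Lemma \ref{l:covariant}. In both cases equality follows from \eqref{sphere value}.
\end{proof}

\end{document}
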